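# Homomorphism indistinguishability is undecidable over every minor-excluding class of unbounded treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homomorphism indistinguishability over a graph class is undecidable whenever the class excludes a minor and has unbounded treewidth. No closure assumption is needed. Hence, for a proper minor-closed class, the problem is decidable exactly when the class has bounded treewidth. This proves the undecidability part of Seppelt's complexity conjecture. We also prove that the problem for outerplanar graphs is complete for polynomial identity testing (PIT). The remaining part of the conjecture is therefore equivalent to PIT ∈ P.

## 1. Introduction

For a class $\mathcal F$ of finite simple graphs, $\mathrm{HomInd}(\mathcal F)$ is the following problem: given graphs $G,H$, decide whether $\hom(F,G)=\hom(F,H)$ for all $F\in\mathcal F$. Grohe, Rattan and Seppelt [8] characterise this relation by finite systems of equations for several classes of bounded treewidth. We ask how far effective characterisations can extend.

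### Previous results

- For the class of all graphs, the problem is graph isomorphism (Lovász [10]).
- For every $\mathsf{CMSO}_2$-definable class of bounded treewidth, it is in coRP (Seppelt [17]) and reduces to PIT (Černý and Seppelt [4]). This includes all minor-closed classes of bounded treewidth.
- Černý and Seppelt give a PIT-complete example that is not minor-closed. They leave the minor-closed case open and single out outerplanar graphs.
- For planar graphs, the relation is quantum isomorphism (Mančinska and Roberson [11]), which is undecidable [2, 18]. To my knowledge, this was the only minor-closed class for which undecidability had been established. It does not pass automatically to subclasses or superclasses.
- Roberson [13] conjectured that the relation differs from isomorphism whenever $\mathcal F$ excludes a minor. Neuen and Seppelt [12] proved this for vortex-free classes. A proof in general appears in a working paper of Kristjánsson, Moore, Neuen, Roberson, Seppelt and Young [9]. I know that paper only through the account in [5] and do not use it.

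Following a question of Roberson [13], Seppelt [17] conjectured a classification for proper minor-closed classes: $\mathrm{HomInd}(\mathcal F)$ is in P if $\mathcal F$ has bounded treewidth, and is undecidable otherwise.

### New results

**Theorem 1.** For every $t$ there is an algorithm that, given a Turing machine $M$, constructs simple graphs $G,H$ with the following properties.

1. If $M$ does not halt, then $\hom(F,G)=\hom(F,H)$ for every $K_t$-minor-free graph $F$.
2. If $M$ halts, then $\hom(F,G)\ne\hom(F,H)$ for **every** $K_t$-minor-free graph $F$ of sufficiently large treewidth.

Hence $\mathrm{HomInd}(\mathcal F)$ is $\Pi^0_1$-hard, and so undecidable, for every class $\mathcal F$ that excludes a minor and has unbounded treewidth.

Examples are the graphs embeddable in any fixed surface, apex graphs, $K_t$-minor-free graphs for $t\ge5$, cubic planar graphs, and square grids.

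**Theorem 2.** Homomorphism indistinguishability over outerplanar graphs is PIT-complete under polynomial-time reductions.

By [14], the same then holds for exact feasibility of the first Lasserre relaxation of graph isomorphism. Combining the theorems with the known upper bounds gives the following.

**Corollary 3.**

1. For minor-closed $\mathcal F$, the problem $\mathrm{HomInd}(\mathcal F)$ is decidable if and only if $\mathcal F$ has bounded treewidth or contains all graphs.
2. For $\mathsf{CMSO}_2$-definable $\mathcal F$ excluding a minor, it is decidable if and only if $\mathcal F$ has bounded treewidth.
3. Seppelt's conjecture holds in full if and only if PIT ∈ P.

In Theorem 1, "minor" cannot be replaced by "topological minor": over graphs with no topological $K_5$, the relation is isomorphism [12].

### Method

We encode a degree-two cohomology class of a finely triangulated complex in a pair of graphs. The main step, Theorem 4, shows that a $K_t$-minor-free graph can distinguish the pair only if the class is nonzero on a surface of bounded genus. Conversely, if the class is nonzero on a sphere, a large grid minor suffices. We then reduce the word problem for groups to telling these cases apart. Section 5 proves Theorem 2 independently.

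## 2. Graphs placed in a complex

In Sections 2–4, all homology and cohomology has coefficients in $\mathbb F_2$. Edge sets are added by symmetric difference. A *cycle* is an edge set with all degrees even. A *circuit* is the edge set of a connected 2-regular subgraph.

Fix a union $X$ of closed faces of dimension at most 2 of a cube $[0,1]^N$, and fix $\omega\in H^2(X)$. A closed connected surface $\Sigma$ *carries* $\omega$ if $\omega(f_*[\Sigma])=1$ for some continuous $f:\Sigma\to X$. Its *Euler genus* is $2-\chi(\Sigma)$. Distances are $\ell^\infty$-distances, and balls are closed and centred in $X$.

Let $\mathcal R$ be the simplicial complex whose simplices are the finite subsets of $X$ of diameter less than $1/4$. The convex hull of such a set lies in the open $1/4$-neighbourhood of $X$. Applying $x\mapsto\min(1,\max(0,2x-\tfrac12))$ to every coordinate maps this neighbourhood into $X$. On $X$, this map is homotopic to the identity.

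We thus obtain a map $|\mathcal R|\to X$. Represent the pullback of $\omega$ by a simplicial cocycle $\omega(x,y,z)$, taken to be zero when two arguments coincide. For any four points of diameter less than $1/4$,

$$\omega(p,x,y)+\omega(p',x,y)=\omega(p,p',x)+\omega(p,p',y).\tag{1}$$

A *placement* of a graph $F$ is a map $\varphi:V(F)\to X$. We measure vertex sets by their images, and edge sets by the images of their ends. For a cycle $C$ of diameter less than $1/4$, put

$$\theta(C)=\sum_{uv\in C}\omega(p,\varphi u,\varphi v),$$

where $p\in X$ is any point whose addition keeps the diameter below $1/4$. By (1), $p$ can be replaced by the image of any vertex of $C$, so its choice is irrelevant. Extend $\theta$ additively to cycles whose connected components each have diameter less than $1/4$. Two facts are immediate.

**(A)** If every component of a subgraph has diameter less than $1/4$, then $\theta$ is linear on its cycle space.

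**(B)** A sequence of points that lies in $m$ balls of radius $\rho$, and has steps of length at most $r$, has diameter at most $m(2\rho+r)$.

For $r<1/4$, an *$r$-obstruction* in a placed graph is a finite list of cycles $C_i$, each of diameter at most $r$, such that

$$\sum_i C_i=0,\qquad \sum_i\theta(C_i)=1.$$

By (A), we may always take the $C_i$ to be circuits.

**Theorem 4.** For every $t$ there are $g\in\mathbb N$ and $\varepsilon\in(0,1/4)$, independent of $X$ and $\omega$, with the following property. If a placed $K_t$-minor-free graph has an $\varepsilon$-obstruction, then a surface of Euler genus at most $g$ carries $\omega$.

We first prove three lemmas that hold for arbitrary graphs.

**Lemma 5 (deleting balls).** Suppose $F$ has an $r$-obstruction and $A\subseteq V(F)$ lies in $m\ge1$ balls of radius $\rho$. If $r'=m(2\rho+3r)<1/4$, then $F-A$ has an $r'$-obstruction.

*Proof.* Consider the circuits of the obstruction that meet $A$. By (B), the components of their union have diameter at most $r'$. Their sum $Z$ equals the sum of the other circuits, so $Z$ avoids $A$. Replace them by a decomposition of $Z$ into circuits. By (A), the total value of $\theta$ is unchanged. ∎

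In a tree decomposition, an *adhesion set* is the intersection of two adjacent bags. A *torso* is the graph induced on a bag, with its adhesion sets made into cliques.

**Lemma 6 (torsos).** Suppose $F$ has an $r$-obstruction and a tree decomposition whose adhesion sets have size at most $a$, where $a\ge1$ and $ar<1/4$. Then some torso has an $ar$-obstruction.

In particular, a graph of treewidth at most $w$ has no $r$-obstruction if $(w+1)^2r<1/4$.

*Proof.* Let $F'$ be the union of the torsos, with all edges longer than $r$ removed. Suppose no torso has an $ar$-obstruction. Then each bag $V_x$ has a linear functional $\lambda_x$ on the edge space of $F'[V_x]$ that agrees with $\theta$ on circuits of diameter at most $ar$.

For adjacent $x,y$, every circuit of $F'[V_x\cap V_y]$ has diameter at most $ar$. So on this graph $\lambda_x+\lambda_y$ is a coboundary $uv\mapsto h(u)+h(v)$. Extend $h$ by zero and add its coboundary to $\lambda_y$. This changes no value on a cycle. Doing so outwards from a root makes the functionals agree, and they combine to a functional $\lambda$ on $F'$.

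Let $C$ be a circuit of diameter at most $r$. In $F'[V(C)]$, every adhesion set induces a clique. An induced circuit has no separating clique, so each induced circuit of this graph lies in a bag. Induced circuits span the cycle space, so (A) gives $\lambda(C)=\theta(C)$. Summing over the obstruction gives $0=1$.

For the last assertion, take $a=w+1$. An $ar$-obstruction on at most $w+1$ vertices would lie in a subgraph with components of diameter less than $1/4$, contradicting (A). ∎

Call a placed graph *$r$-critical* if it has an $r$-obstruction, but no proper spanning subgraph has one **under any placement**. All its edges then have length at most $r$.

**Lemma 7 (folding).** Let $(F,\varphi)$ be $r$-critical, and let $E(F)=A\sqcup B$. Suppose the set $S$ of vertices incident with both parts lies in $m\ge1$ balls of radius $\rho\ge r$, where $21^{3m}\rho<1/100$. Then $A$ or $B$ lies in $m$ balls of radius $5\cdot21^{3m}\rho$.

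*Proof.* Start with $s=\rho$ and the set $P$ of centres. If two centres are within $20s$, delete one. If a centre has a coordinate in $(0,1)$ within $20s$ of $0$ or $1$, round that coordinate. After either operation, replace $s$ by $21s$.

A point of $X$ has at most two coordinates in $(0,1)$, so this process stops within $3m$ steps. Put $d(v)=\operatorname{dist}(\varphi v,P)$. Then $d\le s$ on $S$. Each component of the subgraph induced on $\{d\le5s\}$ lies within $5s$ of a single centre, so (A) applies to this subgraph.

Give a circuit of the obstruction *type 0* if it meets $S$. Otherwise give it *type $A$* or *type $B$*, according to the part containing it. Let $Z_0,Z_A,Z_B$ be the sums of the circuits of each type. Circuits of type 0 lie in $\{d\le2s\}$, and $Z_0=Z_A\sqcup Z_B$. By (A),

$$1=\Big(\theta(Z_A)+\sum_{\text{type }A}\theta(C)\Big)+\Big(\theta(Z_B)+\sum_{\text{type }B}\theta(C)\Big).$$

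By symmetry, assume that the second bracket is zero. Let $F'$ be obtained by deleting the edges of $B$ that have an end with $d>5s$. It suffices to find an $r$-obstruction in $F'$ under some placement, since criticality then gives $F'=F$.

Define a placement $\psi$ as follows. If $v$ is incident with $B$ and $d(v)\le5s$, let $p$ be its nearest centre, put $h=\max(0,4s-d(v))$, and set

$$\psi(v)_i=\operatorname{median}\big(p_i-h,\ \varphi(v)_i,\ p_i+h\big).$$

Leave all other vertices in place. This map has three properties.

- It takes values in $X$. Indeed, if $\varphi(v)_i\in\{0,1\}$, then $p_i=\varphi(v)_i$ by the choice of $P$. So $\psi(v)$ lies in every face containing $\varphi(v)$.
- It fixes all vertices with $d\le2s$, and hence all vertices incident with $A$.
- Among vertices incident with $B$ and within $5s$ of a given centre, it does not increase distances. It sends those with $d\ge4s$ to that centre.

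Call a type-$B$ circuit *near* if it has a vertex with $d\le4s$, and *far* otherwise. The sum $Y$ of the far circuits equals $Z_B$ plus the sum of the near ones. Hence $Y$ lies in $\{4s<d\le5s\}$, and $\psi$ collapses each circuit of $Y$ to a point.

Replace the far circuits by a circuit decomposition of $Y$. The new list lies in $F'$, sums to zero, and consists of circuits of $\psi$-diameter at most $r$. By (A), the near circuits and $Y$ together contribute

$$\theta_\psi(Z_B)=\theta_\varphi(Z_B)=\sum_{\text{type }B}\theta_\varphi(C).$$

The other contributions are unchanged, so the new list is an $r$-obstruction. ∎

## 3. Proof of Theorem 4

Call a graph *$k$-nearly embedded* if it is an edge-disjoint union of $F_0$ and at most $k$ pairwise disjoint graphs $F_j$, called *vortices*, satisfying the following conditions.

- $F_0$ is drawn in a closed connected surface $\Sigma$ of Euler genus at most $k$.
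- There are disjoint closed discs $\Delta_j\subseteq\Sigma$. Each meets $F_0$ exactly in vertices $v_{j,1},\dots,v_{j,n_j}$, in cyclic order on its boundary. These are precisely the vertices common to $F_j$ and $F_0$.
- $F_j$ has a path decomposition $W_{j,1},\dots,W_{j,n_j}$ with $v_{j,i}\in W_{j,i}$ and $|W_{j,i}|\le k$.

This property is preserved by deleting edges. We use two published results.

**Structure theorem** (Robertson and Seymour [15, XVI]). For every $t$ there is $k$ such that every $K_t$-minor-free graph has a tree decomposition with adhesion sets of size at most $k$, in which each torso becomes $k$-nearly embedded after deleting at most $k$ vertices.

**Radius bound** (see [7]). A connected graph of Euler genus at most $k$ and radius at most $d$ has treewidth less than $(2k+3)(d+1)$.

Suppose a $K_t$-minor-free graph has an $\varepsilon$-obstruction. Lemma 6, followed by Lemma 5 with $\rho=0$, gives a $k$-nearly embedded graph with an $r$-obstruction, where $r=3k^2\varepsilon$. By deleting edges and changing the placement, we obtain an $r$-critical, $k$-nearly embedded graph $F$. Fix an obstruction $(C_i)$ in $F$ consisting of circuits. We prove the theorem with $g=k$.

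All implied constants below depend only on $k$. Call a set *small* if its diameter is $O(r)$, and *confined* if it lies in $O(1)$ balls of radius $O(r)$. By (B), a confined subgraph of $F$ has small components. Each of the four steps enlarges the constants only a bounded number of times. We choose $\varepsilon$ last, so that every use of (A) and Lemmas 5–7 is valid.

By adding isolated vertices, assume $n_j\ge3$. Let $\Gamma$ be the embedded multigraph formed by $F_0$ and the circles $\partial\Delta_j$. The arc $e_{j,i}$ from $v_{j,i}$ to the next boundary vertex is a *virtual edge*. We use the standard fact that a cycle of an embedded graph is null-homologous exactly when it bounds a set of faces.

A face of $F_0$ is *outer* if it contains the interior of some $\Delta_j$, and *inner* otherwise. An edge of $F_0$ is *outer* if it is incident with an outer face. Inner faces are also faces of $\Gamma$. Every other face of $\Gamma$ is incident with a virtual edge.

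### Step 1. A subgraph without obstructions

A *piece* is a connected component of some edge set $C_i\cap E(F_0)$. It is either a circuit or a path with its ends on $\Delta=\bigcup_j\Delta_j$. So it has a class in $H_1(\Sigma,\Delta)$, a space of dimension at most $2k$.

Choose one representative piece for each class that occurs. Their union $E^*$ is confined. Let $T$ be the subgraph of $F$ formed by $E^*$, the outer edges and the vortex edges.

*We claim that $T$ has no $O(r)$-obstruction.* By Lemmas 5 and 6, it suffices to show that the outer edges and vortex edges form a graph of bounded treewidth.

Take the subgraph of $\Gamma$ formed by the outer and virtual edges. In every face of $\Gamma$ incident with a virtual edge, add a vertex and join it to all vertices of this subgraph on that face. The result is still drawn in $\Sigma$. Every vertex is within graph distance 3 of one of the at most $k$ vertices placed in the discs. Each component therefore has radius at most $7k$, and hence bounded treewidth.

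In a tree decomposition of this graph, replace each $v_{j,i}$ by $W_{j,i}$. The vortex bags containing a given vertex correspond to a path of virtual edges. So the result is a tree decomposition of bounded width covering all outer and vortex edges. This proves the claim.

### Step 2. Moving the circuits into $T$

Let $Q$ be a piece, let $Q^*$ be its representative, and put $Z=Q+Q^*$. The class of $Z$ in $H_1(\Sigma,\Delta)$ is zero, so adding suitable virtual edges makes $Z$ a null-homologous cycle. We can therefore two-colour the faces of $\Gamma$ outside the discs so that an edge of $F_0$ separates different colours exactly when it belongs to $Z$.

Colour the edges as follows.

- Edges of $Z$ are coloured arbitrarily.
- Every other edge of $F_0$ takes the colour of its two sides.
- A virtual edge takes the colour of its side outside the disc.
- A vortex edge takes the colour of some $e_{j,i}$ for which $W_{j,i}$ contains both its ends.

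The edges $e_{j,i-1}$ and $e_{j,i}$ have different colours exactly when $v_{j,i}$ has odd degree in $Z$. This happens for at most four pairs $(j,i)$. The vortex bags containing any given vertex form an interval. Consequently, a vertex incident with edges of $F$ of both colours lies on $Z$ or in one of these four bags $W_{j,i}$.

Such vertices lie in $4k+2$ balls of radius $r$. By Lemma 7, one colour class of $E(F)$ is confined. Let $D$ be the set of inner faces of that colour. The edges incident with $D$ have that colour or lie in $Z$, so they form a confined set. Moreover, $Z+\partial D$ consists of outer edges. Hence $Q+\partial D\subseteq T$.

Faces need not be discs, so we pass to *facial walks*: the closed walks traced by the boundary circles of a regular neighbourhood of $F_0$. Each side of each edge belongs to exactly one facial walk. For a walk $w$, let $\partial w$ be its edge set modulo 2, and extend $\partial$ additively to sets of walks.

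The union of $Q$ and the facial walks of $D$ is confined. Its component containing $Q$ is therefore small. Let $S_Q$ be the set of facial walks of $D$ in this component. Restricting $Q+\partial D$ to the component gives $Q+\partial S_Q\subseteq T$.

Now put
$$C_i'=C_i+\sum_{Q\text{ a piece of }C_i}\partial S_Q.$$
This is a cycle in $T$. Each component just used meets $C_i$, so $C_i$, $C_i'$ and all the walks involved lie in one small subgraph. Apply (A) there and sum over $i$. We obtain a set $S$ of small facial walks of inner faces such that

$$\partial S=\sum_iC_i',\qquad \sum_{w\in S}\theta(\partial w)+\sum_i\theta(C_i')=1.\tag{2}$$

### Step 3. Boundaries of blocks are confined

Call two walks of $S$ adjacent if they share an edge. Call the resulting connected components $S_b$ *blocks*. Then $\partial S$ is the disjoint union of the $\partial S_b$. *We claim that each $\partial S_b$ is confined.*

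Fix $w_0\in S_b$. An edge $e\in\partial S_b\setminus E^*$ lies in $T$ by (2), so it is outer. Form a walk in the dual graph of $\Gamma$ as follows. Start in the face of $w_0$, and reach the inner side of $e$ by crossing only edges with both sides in $S_b$. Then cross $e$, and finally cross one virtual edge into a disc $\Delta_j$. Let $\gamma_e$ be the set of edges crossed an odd number of times.

Choose at most $k$ cycles that span the cycle space of $\Gamma$ modulo face boundaries. The *type* of $e$ consists of the index $j$ and the parities of the intersections of $\gamma_e$ with these cycles. There are at most $k2^k$ types. It suffices to show that two distinct edges $e,e'$ of the same type are at distance $O(r)$.

The set $\gamma_e+\gamma_{e'}$ comes from a closed dual walk, so it meets every face boundary evenly. It also meets the chosen cycles evenly. It is therefore a cut of $\Gamma$. By construction, this cut:

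- contains at most two virtual edges;
- contains no outer edges except $e,e'$;
- meets $\partial S$ exactly in $\{e,e'\}$.

Extend the bipartition defining the cut to $V(F)$, by putting each remaining vortex vertex $u$ on the side of some $v_{j,i}$ with $u\in W_{j,i}$. By the interval property, every crossing vortex edge has an end in a bag $W_{j,i}$ for which $e_{j,i}$ is in the cut. Thus the set $U$ of crossing edges of $T$ is confined, and $U\cap\partial S=\{e,e'\}$.

Link two edges of $U$ if they lie in a common $C_i'$. Let $U_0$ be the set of edges reachable from $e$ by such links. Each $C_i'$ is small and $U$ is confined, so $U_0$ is small by (B).

Each cycle $C_i'$ meets $U$ evenly, and this intersection lies wholly inside or wholly outside $U_0$. By (2), $\partial S$ meets $U_0$ evenly. Since $e\in U_0$, we conclude that $e'\in U_0$. This proves the claim.

### Step 4. The surface

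By Step 3, the components of each cycle $\partial S_b$ are small. All these components, together with the $C_i'$, form a list of small cycles in $T$ with sum zero. By Step 1,
$$\sum_i\theta(C_i')=\sum_b\theta(\partial S_b).$$
Substituting in (2), we find a block with

$$\sum_{w\in S_b}\theta(\partial w)+\theta(\partial S_b)=1.\tag{3}$$

Take a polygon for each $w\in S_b$, and glue two sides whenever they represent the same edge. This gives a compact connected surface $M$. Cap its boundary circles with discs to obtain a closed surface $\widehat M$.

Capping a connected subsurface never increases Euler genus. First cap a regular neighbourhood of the component of $F_0$ containing $S_b$. The resulting surface has Euler genus at most $k$, and the interior of $M$ embeds in it. Hence $\widehat M$ also has Euler genus at most $k$.

The boundary of each polygon and each cap is a small closed walk in $F$. The cap walks lie in $\partial S_b$ and sum to $\partial S_b$. Map each polygon and cap to $|\mathcal R|$ by coning its boundary from one of its vertices. The value of $\omega$ on the resulting map $\widehat M\to|\mathcal R|\to X$ is the left side of (3). Thus $\widehat M$ carries $\omega$. ∎

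## 4. Proof of Theorem 1

### 4.1 From cohomology classes to graphs

Fix $t$, and take $g,\varepsilon$ from Theorem 4. Graphs excluding a fixed minor have bounded degeneracy, so we may fix $q$ such that all $K_t$-minor-free graphs are $q$-colourable.

Let $\mathcal K$ be a linear triangulation of $X$ whose simplices have diameter at most $\varepsilon/2$. Let $b$ be a 2-cochain of $\mathcal K$ representing $\omega$. A *local solution* on a simplex $\sigma$ assigns an element of $\mathbb F_2$ to each edge of $\sigma$, with sum $b(\sigma)$ if $\sigma$ is a triangle.

The graph $G(b)$ has vertices $(\sigma,x,c)$, where $x$ is a local solution on $\sigma$ and $c\in[q]$. Two vertices $(\sigma,x,c)$ and $(\sigma',x',c')$ are adjacent if $c\ne c'$ and $x,x'$ agree on all common edges of $\sigma,\sigma'$. Define $G(0)$ in the same way from the zero cochain.

This is a variant of the constructions in [2, 3], and the counting argument below follows Roberson [13]. A related variant adapted to minors appears in [6].

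Say that $F$ *refutes* $b$ if there are simplices $(\sigma_v)_{v\in V(F)}$ for which no choice of local solutions agrees across every edge of $F$. For fixed simplices, the agreeing choices are the solutions of a linear system. Its homogeneous version is the system for the zero cochain. A linear system has either no solutions or as many as its homogeneous version. Summing over all choices of simplices and all proper colourings gives, for $q$-colourable $F$,

$$\hom(F,G(b))\ne\hom(F,G(0))\iff F\text{ refutes }b.\tag{4}$$

**Lemma 8.** If $F$ refutes $b$, then $F$ has an $\varepsilon$-obstruction under some placement.

*Proof.* Let $\varphi(v)$ be a vertex of $\sigma_v$. The inconsistent system has variables $x_{v,e}$ for the edges $e\subseteq\sigma_v$. Its equations are the triangle equations, and $x_{u,e}+x_{v,e}=0$ whenever $uv\in E(F)$ and $e\subseteq\sigma_u\cap\sigma_v$.

Some of these equations sum to $0=1$. Let $A\subseteq V(F)$ record the triangle equations used. Let $Z_e\subseteq E(F)$ record the agreement equations used for $e$. Then
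$$\partial Z_e=\{v\in A:e\subseteq\sigma_v\},\qquad \sum_{v\in A}b(\sigma_v)=1.$$
Each $|\partial Z_e|$ is even, so $\sum_{v\in A}\sigma_v$ is a 2-cycle of $\mathcal K$. Hence $\sum_{v\in A}\omega(\sigma_v)=1$.

For each vertex $p$ of $\mathcal K$, put $C_p=\sum_{e\ni p}Z_e$. A triangle containing $p$ has two edges containing $p$, so $C_p$ is a cycle. It lies within $\varepsilon/2$ of $p$. Every $e$ has two ends, so $\sum_pC_p=0$. Finally, (1) gives

$$\begin{aligned}\sum_p\theta(C_p)&=\sum_{e=pp'}\ \sum_{uv\in Z_e}\big(\omega(p,\varphi u,\varphi v)+\omega(p',\varphi u,\varphi v)\big)\\&=\sum_{v\in A}\ \sum_{pp'\subseteq\sigma_v}\omega(p,p',\varphi v)=\sum_{v\in A}\omega(\sigma_v)=1.\end{aligned}$$

So the $C_p$ form an $\varepsilon$-obstruction. ∎

**Lemma 9.** If the sphere carries $\omega$, then every graph of sufficiently large treewidth refutes $b$.

*Proof.* By simplicial approximation, there is a simplicial map $f$ from a triangulated sphere to $\mathcal K$ with $\sum_\tau f^*b(\tau)=1$. Let $P$ be the planar dual graph of the triangulation, and put $\sigma_\tau=f(\tau)$.

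Suppose agreeing local solutions exist. Give each edge $a$ of the sphere the value that its two triangles assign to $f(a)$, or zero if $f$ collapses $a$. The values around each triangle $\tau$ sum to $f^*b(\tau)$. Summing over all triangles gives $0=1$. Thus $P$ refutes $b$.

Now suppose $P$ is a minor of $F$. Assign $\sigma_\tau$ to the whole branch set of $\tau$, and arbitrary simplices to the other vertices. Agreeing local solutions would be constant on each branch set, and would give agreeing local solutions for $P$. So $F$ refutes $b$.

By the excluded grid theorem [15, V], every graph of sufficiently large treewidth has $P$ as a minor. ∎

### 4.2 From words to cohomology classes

By the Novikov–Boone theorem, there is a finitely presented group $\Lambda$ for which one can compute, from a machine $M$, a word $w$ such that $w=1$ in $\Lambda$ exactly when $M$ halts [16, Chapter 12].

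Put $n=2g+4$. Take copies $Y_1,\dots,Y_n$ of a presentation complex of $\Lambda$. Join a new point $o$ to their base points by edges $a_1,\dots,a_n$, and call the result $W$. Form $X$ by attaching one more 2-cell along
$$a_1w_1a_1^{-1}\cdots a_nw_na_n^{-1},$$
where $w_i$ is the copy of $w$ in $Y_i$. Let $\omega$ be the class of the cellular cochain equal to 1 on this cell and 0 on all others.

**Lemma 10.** If $w=1$, the sphere carries $\omega$. If $w\ne1$, every surface carrying $\omega$ has Euler genus at least $n/2>g$.

*Proof.* If $w=1$, the attaching loop bounds a disc in $W$. This disc and the new cell give the required sphere.

For $w\ne1$, we use the standard method of pictures. Suppose $f:\Sigma\to X$ shows that $\Sigma$ carries $\omega$. After a homotopy, there are $m$ disjoint discs in $\Sigma$, each mapped by the characteristic map of the new cell, and the rest of $\Sigma$ maps into $W$. The number $m$ is odd. Choose such a map with $m$ odd and as small as possible.

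Outside the discs, make $f$ transverse to the midpoints of the edges $a_i$. Their preimages are disjoint arcs and circles. Each disc has $2n$ arc ends, labelled $i^+$ and $i^-$ according to the occurrences of $a_i$ and $a_i^{-1}$.

Suppose an arc joins two equal labels. It then joins two distinct discs. Together with a thin band along the arc, they form a disc whose boundary maps to a path followed by its reverse. Remapping this disc into $W$ decreases $m$ by two, a contradiction. So every arc joins an $i^+$ to an $i^-$.

The discs and bands along the $mn$ arcs form a subsurface of Euler characteristic $m-mn$. Call the intervals between consecutive arc ends on a disc *corners*. There are $mn$ corners mapping through $o$, and $mn$ corners reading some $w_i$. Each arc has one side facing $o$ and one facing some $Y_i$. Hence each boundary circle of the subsurface uses only one kind of corner.

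A circle of the first kind passes through the indices $1,\dots,n$ in cyclic order. It uses at least $n$ corners, so there are at most $m$ such circles.

A circle of the second kind with just one corner represents a conjugate of $w_i^{\pm1}$. This is nontrivial in the free product $\pi_1(W)$, so the circle cannot bound a disc of the complement. Thus at most $mn/2$ circles of the second kind bound such discs.

Every other component of the complement has nonpositive Euler characteristic. Therefore
$$\chi(\Sigma)\le m-mn+m+\frac{mn}2=m\Big(2-\frac n2\Big)\le2-\frac n2.\qquad∎$$

### 4.3 The reduction

Given $M$, construct $X$ and triangulate it on a vertex set $[N]$. Radial projection identifies it with
$$\{x\in[0,1]^N:\ \max_i x_i=1,\ \operatorname{supp}(x)\text{ is a simplex}\}.$$
This is a union of cube faces of dimension at most 2. Subdivide it by a fine grid and diagonals to obtain $\mathcal K$. Let $b$ be the indicator function of one triangle in the new cell; it represents $\omega$. Output $G(b)$ and $G(0)$. All these steps are effective, since $g,\varepsilon,q$ are fixed constants.

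If $M$ does not halt, Lemma 10, Theorem 4 and Lemma 8 show that no $K_t$-minor-free graph refutes $b$. If $M$ halts, Lemmas 10 and 9 show that every graph of sufficiently large treewidth refutes $b$. Theorem 1 follows from (4). ∎

## 5. Proof of Theorem 2

The reduction to PIT is in [4]. For hardness we use the problem EquSLP, which is polynomial-time equivalent to PIT [1]. Its input is a straight-line program that starts from $a_0=1$ and uses $+,-,\times$. The question is whether the last value is zero.

### 5.1 Arithmetic by reflections

Let $n\ge4$ be a power of 4. Call an orthogonal $n\times n$ matrix *flat* if all its entries are $\pm1/\sqrt n$. Call it *basic* if it is given as a product of two flat matrices.

**Lemma 11.** From an EquSLP instance one can construct, in polynomial time, a straight-line program that starts from basic matrices and uses products and inverses. Its output is $I$ exactly when the integer output is zero.

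*Proof.* Write $J$ for an all-ones matrix. The matrix $L=I_4-\frac12J_4$ and its tensor powers are flat involutions. If $H$ is the tensor power of order $n$, every signed permutation matrix $P=H(HP)$ is basic.

Let $D=\operatorname{diag}(-1,1,1,1)$, and let $H'$ be the tensor power of order $n/4$. Then
$$LDL\otimes I=(L\otimes H')(DL\otimes H')$$
is basic. Each of its columns has exactly four nonzero entries, all $\pm\frac12$. Conjugating a single sign change by it, and then by signed permutations, yields the matrix acting as $L$ on any four chosen coordinates.

The program maintains the reflection $R_\psi=I-2\psi\psi^{\mathsf T}$ for a unit vector $\psi$, starting with $\psi=e_1$. Conjugating by an already computed matrix $O$ replaces $\psi$ by $O\psi$. We label each coordinate *live*, *waste* or *fresh*. Fresh coordinates are zero. Two operations are available.

**(i)** Using $L$ and sign changes, turn coordinates $(x,y,0,0)$ into two copies each of $(x+y)/2$ and $(x-y)/2$. For $y=0$, this gives four copies of $x/2$.

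**(ii)** Take three distinct live coordinates with values $x,y,z$. Let $U$ be the signed permutation that does the following:

- It swaps the positions of $x$ and $y$.
- It swaps every other live position with its own fresh position.
- It rotates the waste positions in pairs through a right angle, using one fresh position if their number is odd.

Then $\langle\psi,U\psi\rangle=2xy$, so
$$R_\psi U\psi=U\psi-4xy\,\psi.$$
Replace $\psi$ by this vector. All live values except $x,y$ survive in their new positions, and the old position of $z$ now holds $-4xyz$.

We maintain live values $\lambda a_0,\dots,\lambda a_l$ with a common factor $\lambda\ne0$. To simulate an instruction, first use (i) to make equally many copies of each value, at least $3(l+2)$ and at most $O(l+1)$. This only changes $\lambda$.

For $a_i\pm a_j$, apply (i) to two spare copies and halve one copy of every earlier value. For $a_ia_j$, use (ii) to form $-4\lambda^3a_ia_ja_0$ and $-4\lambda^3a_ha_0a_0$ for all $h\le l$. Declare the leftover coordinates waste.

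This uses polynomially many operations and coordinates, so $n$ can be chosen polynomially large. Finally, let $D_o$ change the sign of the output coordinate. Two reflections commute exactly when their axes are equal or orthogonal. Since $\psi$ has another nonzero coordinate $\lambda a_0$, we have $(R_\psi D_o)^2=I$ exactly when the output is zero. ∎

Introduce a matrix variable for each line of this program. Write each instruction as an equation, and add the equation "output $=I$". After copying variables by double inversion where necessary, every equation has the form

$$x_1^{\pm1}C_1\cdots x_l^{\pm1}C_l=I,\tag{5}$$

with distinct variables, $l\ge1$, and basic constants $C_i$, possibly equal to $I$. Call this system $\mathcal S$. Let $\mathcal S_0$ be the system obtained by replacing all constants by $I$. Then $\mathcal S_0$ has an orthogonal solution, and $\mathcal S$ has one exactly when the integer output is zero.

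### 5.2 The graphs

We build a graph from each system in the same way. Choose $B=\mathbb F_2^d$ of polynomial size, and assign distinct characters $\chi$ of $B$ to the equations. For any character $\chi$, let $P_\chi$ be the orthogonal projection of $\mathbb R^{\{\pm1\}\times B}$ onto the function $(s,\beta)\mapsto s\chi(\beta)$. Put $\kappa=2|B|\sqrt n$. For flat $H$, the matrix $\kappa H\otimes P_\chi$ has entries $\pm1$ and zero row and column sums.

A *register* is a copy of $[n]\times\{\pm1\}\times B$. Each variable $x$ has two registers $s_x,t_x$, joined by a *variable link* labelled $x$. Each occurrence of a constant $C=H_1H_2$ has a private auxiliary register.

An equation (5) determines a cycle through $3l$ distinct registers. A factor $x^{\pm1}$ traverses its variable link forwards or backwards. A factor $H_1H_2$ passes through its auxiliary register along two *flat links*, labelled $H_1$ and $H_2$.

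The graph has the following edges.

- Across a variable link, two vertices are adjacent if their $B$-coordinates agree. Call this adjacency block $E$.
- Across a flat link labelled $H$ in the equation with character $\chi$, the adjacency block is $\frac12(J+\kappa H\otimes P_\chi)$.
- Each register is completely joined to its own independent set of *markers*.

All vertices of a register have the same degree, independently of the constants. Choose polynomially bounded marker sizes, the same for both systems, so that the degrees of the registers differ from one another and from those of the markers.

An *expression* is built from $I$ and $J$ by linear combinations, matrix products, transposes, and entrywise multiplication $\odot$ by $I$ or by the adjacency matrix $A$. We use the following instance of the homomorphism-tensor correspondence [8, 14].

> Two graphs are homomorphism indistinguishable over outerplanar graphs if and only if every expression has the same sum of entries in both.

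Indeed, consider outerplanar graphs with two labelled vertices that are equal or consecutive on the outer circle. These are closed under concatenation, reversal, and joining or identifying the labels; a loop gives the zero matrix. So every expression is a linear combination of their homomorphism matrices. Conversely, an outerplanar graph on at least three vertices is a spanning subgraph of a triangulated polygon. Recursively splitting at the triangle on a base edge gives an expression for it.

### 5.3 If the output is zero

Fix orthogonal solutions of both systems. For each character $\chi$, form a graph on the registers from all variable links and the flat links of the equation assigned $\chi$, if there is one. Its only possible cycle is that equation's cycle, along which the labels multiply to $I$.

For registers $a,b$ in one component, the product $g_\chi(a,b)$ of the labels along a path from $a$ to $b$ is therefore well defined. Consider the following matrices, each supported on the indicated block:

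- $J_{ab}$ and $I_{aa}$, for all registers and marker sets $a,b$;
- $E_{ab}$, for $a,b\in\{s_x,t_x\}$ and each variable $x$;
- $T^\chi_{ab}=g_\chi(a,b)\otimes P_\chi$, whenever defined.

We check that their span is closed under all the operations, with the same coefficients for both systems.

Transposition exchanges $a$ and $b$. Products of the matrices $I,J,E$ do not depend on the constants. A product of a $T$ with a $J$ or an $E$ vanishes, by summing over the sign coordinate. The product $T^\chi_{ab}T^{\chi'}_{bc}$ equals $T^\chi_{ac}$ if $\chi=\chi'$, and is zero otherwise.

Every listed matrix in a diagonal block has constant diagonal, equal to $1$ or $1/(2|B|)$. This handles entrywise multiplication by $I$.

On a variable link, entrywise multiplication by $A$ acts by
$$J\mapsto E,\qquad E\mapsto E,\qquad T^\chi\mapsto\frac1{|B|}\sum_{\chi'}T^{\chi'}.\tag{6}$$
The last formula holds because $g_{\chi'}(s_x,t_x)$ is the value of $x$ for every $\chi'$.

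On a flat link, the auxiliary register is private, so the only listed matrices are $J$ and the $T^\chi$ of its equation. Both $J$ and $\kappa T^\chi$ are sent to $\frac12(J+\kappa T^\chi)$. Every other block of $A$ is $J$ or zero.

Finally, the entry sums of the listed matrices agree for the two systems. So all expressions have equal entry sums, and the graphs are indistinguishable over outerplanar graphs.

### 5.4 If the output is nonzero

The projection onto each register is a polynomial in the degree matrix $I\odot A^2$, with the same polynomial for both graphs. Expressions can therefore extract blocks. In particular, $(2A_{ab}-J_{ab})/\kappa$ gives $H\otimes P_\chi$ on a flat link.

Let $\operatorname{val}(x)$ be the value obtained by running the matrix program, and put $Q=\sum_\chi P_\chi$. We claim that one expression, valid for both systems, gives $\operatorname{val}(x)\otimes Q$ in block $(s_x,t_x)$.

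Proceed by induction along the program. Multiply the available blocks along the rest of the cycle of the equation defining $x$. This gives $\operatorname{val}(x)\otimes P_\chi$. As in (6), entrywise multiplication by $|B|A$ turns it into $\operatorname{val}(x)\otimes Q$.

Now multiply around the cycle of the output equation and take the trace, which is the entry sum after entrywise multiplication by $I$. The result is the trace of the output matrix. For $\mathcal S_0$ it is $n$. For $\mathcal S$ it is less than $n$, because the output is orthogonal and differs from $I$. So some outerplanar graph distinguishes the two graphs. This proves Theorem 2. ∎
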